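\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\gp}[1]{\langle #1\rangle}
\newcommand{\dl}{\operatorname{dl}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Halt}{\mathcal K}
\newcommand{\Dig}{\mathcal D}
\newcommand{\Lin}{\mathcal L}
\newcommand{\Pat}{\mathcal P}
\newcommand{\Forb}{\mathcal F}
\title{\bfseries Finite presentations of solvable groups:\\
an Adian--Rabin theorem via algebraic subshifts}
\author{Claude}
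\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\Halt$ be the halting set. We construct a finitely presented metabelian
group $H$ and, for every finitely presented solvable group $B$, a recursive
sequence of ordinary finite presentations of solvable groups $G_k$ with
\[
 k\in\Halt\ \Longrightarrow\ G_k\cong H,\qquad
 k\notin\Halt\ \Longrightarrow\ G_k''\ne1\ \text{ and }\ B\hookrightarrow G_k.
\]
It follows that no algorithm decides whether a finitely presented solvable group
is metabelian, which answers a question of Cannonito. Derived length three
suffices. More generally, a nontrivial law can be tested in finitely presented
solvable groups if and only if it holds in none of the lamplighter groups
$C_p\wr\Z$. The proof places the domino problem inside a subshift defined by
Laurent relations and turns forbidden patterns into relators.
\end{abstract}

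\section{The recognition theorems}
\label{sec:introduction}

All presentations are ordinary, that is, taken in the variety of all groups.
Write $G(P)$ for the group presented by $P$, $\dl(G)$ for derived length, and
$\Halt\subset\N$ for the halting set. A property of groups is
\emph{recognizable among solvable groups} if some algorithm decides it for
$G(P)$ whenever $P$ is finite and $G(P)$ is solvable. Nothing is required of the
algorithm on other inputs.

\begin{theorem}
\label{thm:main}
For each prime $p$ there is a finitely presented metabelian group
$H_p=A\rtimes\Z^n$, with $A$ abelian of exponent $p$, having the following
property. For every finitely presented solvable group $B$ there is a recursive
sequence of finite presentations $P_k$ whose groups $G_k=G(P_k)$ satisfy:
\begin{enumerate}
\item[(i)] $G_k$ is solvable, $\dl(G_k)\le\dl(B)+4$, and $\dl(G_k)\le3$ if $B=1$;
\item[(ii)] if $k\in\Halt$, then $G_k\cong H_p$;
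\item[(iii)] if $k\notin\Halt$, then $G_k''\ne1$ and $B$ embeds in $G_k$;
\item[(iv)] every finite quotient of $G_k$ is a quotient of $H_p$.
\end{enumerate}
In particular, no algorithm decides whether a finitely presented solvable group
of derived length at most three is metabelian.
\end{theorem}

The last assertion answers Cannonito's Problem~(M3) in the list of Baumslag,
Myasnikov and Shpilrain \cite{BMS}. The full statement is a solvable version of
the theorem of Adian and Rabin \cite{Adian,Rabin}. Suppose that some $H_p$ has a
given property, and that some finitely presented solvable group embeds in no
finitely presented solvable group with that property. Then (ii) and (iii) show
that the property is not recognizable among solvable groups. The group $H_p$
cannot be replaced here by an arbitrary positive example: Baumslag, Cannonito
and Miller \cite{BCM} recognize nilpotent and polycyclic groups among solvable
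groups. For laws we determine the exact boundary.

\begin{theorem}
\label{thm:laws}
For a nontrivial element $w$ of a free group, the following are equivalent.
\begin{enumerate}
\item[(a)] Satisfying the law $w$ is recognizable among solvable groups.
\item[(b)] There is no prime $p$ for which $w$ is a law of $C_p\wr\Z$.
\item[(c)] A finitely presented solvable group satisfies $w$ whenever all its
finite quotients do.
\end{enumerate}
\end{theorem}

For example, the condition $\dl(G)\le d$ is recognizable exactly when $d\le1$.
Every Engel law is recognizable, and no law $[x,y]^m$ with $m\ge2$ is. That (b)
implies (a) and (c) follows quickly from results of Groves \cite{Groves} and
Hall \cite{Hall}; the new content is in the converses.

Jayadevan \cite{Jayadevan} recently proved that the finite presentations of
metabelian groups are recursively enumerable. This supplies one half of the
algorithm that Cannonito asked for. Theorem~\ref{thm:main} shows that the other
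half does not exist, and hence that the least witnesses in \cite{Jayadevan} have
no recursive bound along the sequence $P_k$. The closest earlier negative
results concern other questions about finitely presented solvable groups of
derived length three: the word problem, by Kharlampovich \cite{Kharlampovich},
and the isomorphism problem, by Baumslag, Gildenhuys and Strebel \cite{BGS}.

Our module $A$ consists of the polynomial functions of bounded degree on an
algebraic subshift $X$. The Laurent relations defining $X$ are of the kind used
by Baumslag \cite{Baumslag} and Ledrappier \cite{Ledrappier}. We build a finitely
presented solvable group $\Gamma=M\rtimes H_p$ in which $M$ decomposes over $X$.
Forbidding a finite set $\Pat$ of patterns gives a subshift $Y(\Pat)\subset X$
and a finitely presented quotient $\Gamma(\Pat)$ such that
\begin{equation}
\label{eq:strategy}
 M\text{ has trivial image in }\Gamma(\Pat)
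 \quad\Longleftrightarrow\quad Y(\Pat)=\varnothing.
\end{equation}
We then show that the right side is undecidable.

The induction on the size of a window in Section~\ref{sec:covers} is modelled on
Bieri and Strebel \cite{BS}. Grabowski \cite{Grabowski} encoded Turing machines
in duals of lamp groups, and Lohrey and Steinberg \cite{LS} applied tilings to
membership problems in metabelian groups. The hierarchy in
Section~\ref{sec:domino} adapts ideas of Robinson \cite{Robinson} and of Durand,
Romashchenko and Shen \cite{DRS}. Its realization in $X$ through the Frobenius
map is related to the realization of automatic sequences by linear cellular
automata \cite{RY}.

\section{Notation and classical inputs}
\label{sec:classical}

Put $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$; longer commutators are left-normed.
For a subgroup $T$ and an element or automorphism $y$, let
$[T,y]=\gp{[x,y]:x\in T}$. If $T^y=T$, then $[T,y]$ is a $y$-invariant normal
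subgroup of $T$, and $y$ acts trivially on $T/[T,y]$.

\begin{lemma}[Bieri--Strebel criterion]
\label{lem:BS}
Let $Q\cong\Z^n$ and let $A$ be a finitely generated $\Z Q$-module. Suppose
that, for each nonzero homomorphism $\chi:Q\to\R$, the module $A$ is finitely
generated over one of the monoids $\{\chi\ge0\}$ and $\{\chi\le0\}$. Then
$A\rtimes Q$ is finitely presented.
\end{lemma}

\begin{lemma}[Surjection to pairs]
\label{lem:pairs}
A subgroup of a direct product of $\ell\ge2$ finitely presented groups is
finitely presented if it projects onto the product of every two factors.
\end{lemma}

These are special cases of \cite[Theorem~A]{BS} and \cite[Theorem~A]{BHMS}.

For a set $\Forb$ of binary $h\times h$ arrays, let
$Z(\Forb)\subset\{0,1\}^{\Z^2}$ be the set of configurations in which no member
of $\Forb$ occurs.

\begin{lemma}[Domino problem]
\label{lem:berger}
There is a recursive sequence of such sets $\Forb_k$, with $h$ depending on $k$,
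such that $Z(\Forb_k)=\varnothing$ if and only if $k\in\Halt$.
\end{lemma}

This is Berger's theorem \cite{Berger,Robinson} in binary form. Given Wang tiles
numbered $1,\ldots,m$, code tile $j$ by the block of side $m+2$ with ones exactly
at $(0,0)$, $(1,0)$ and $(j,1)$. Horizontally adjacent ones locate the block
corners. It therefore suffices to forbid the arrays of side $3(m+2)$ that occur
in the code of no correctly tiled $4\times4$ square.

\begin{lemma}[Laws and residual finiteness]
\label{lem:groves}
If a word $w$ is a law of none of the groups $C_p\wr\Z$, then every finitely
generated solvable group satisfying $w$ is virtually nilpotent. Every finitely
generated, virtually abelian-by-nilpotent group is residually finite.
\end{lemma}

The first statement is due to Groves \cite{Groves} and the second to Hall
\cite{Hall}. They are used only for Theorem~\ref{thm:laws}.

\section{Laurent relations and polynomial functions}
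\label{sec:laurent}

Fix a prime $p$, and put
\[
 D=2(p-1),\qquad n=8D.
\]
Choose distinct elements $\alpha_0=0,\alpha_1,\ldots,\alpha_n$ in a finite field
$E$ of characteristic $p$, and set
\[
 t_i=1+\alpha_ix_1+\alpha_i^2x_2+\alpha_i^3x_3+\alpha_i^4x_4,\qquad
 R=E[x_1,\ldots,x_4][t_1^{-1},\ldots,t_n^{-1}].
\]
Thus $t_0=1$. By the Vandermonde determinant, any five of the $t_i$ form a basis
of the polynomials of degree at most one. Let
\[
 Q=\{(q_0,\ldots,q_n)\in\Z^{n+1}:q_0+\cdots+q_n=0\},\qquad
 t^q=t_0^{q_0}\cdots t_n^{q_n}.
\]
Distances in $Q$ are measured in the maximum norm of $\Z^{n+1}$, whose unit
vectors are $e_0,\ldots,e_n$.

Let $N\ge1$; its value, depending only on $p$, will be chosen in
Proposition~\ref{prop:domino}. The group $Q$ acts on $V=R^N$ by $v^q=t^qv$. An
element of the finite subgroup $V_q=(Et^q)^N$ is called a \emph{monomial located
at $q$}. The monomials generate $V$ additively. Expanding $t_i$ in the basis
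$(t_j)_{j\in J}$ gives
\begin{equation}
\label{eq:laurent}
 V_q\subset\sum_{j\in J}V_{q+e_j-e_i}
 \qquad(0\le i\le n,\ J\subset\{0,\ldots,n\},\ |J|=5).
\end{equation}

For $\delta\in\Z^{n+1}$ put $|\delta|=\sum_i\delta_i$ and
\[
 \Delta(\delta)=\{q\in Q:q_i+\delta_i\ge0\text{ for all }i\}.
\]
When nonempty, this set has diameter at most $|\delta|$. Call
$q\in\Delta(\delta)$ \emph{inner} if at most four coordinates of $q+\delta$
vanish.

\begin{lemma}[Inner rewriting]
\label{lem:inner}
Suppose $|\delta|\ge n$.
\begin{enumerate}
\item[(a)] A monomial located at $q\in\Delta(\delta)$ is a sum of monomials
located at inner points within distance $n$ of $q$.
\item[(b)] If $J\subset\{0,\ldots,n\}$ and $|J|>4D$, then any set of at most $D$
inner points lies in $\Delta(\delta-e_j)$ for some $j\in J$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $q$ is not inner, let $J$ index five zero coordinates of $q+\delta$. The other
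$n-4$ coordinates have sum at least $n$, so one of them, say the $i$th, is at
least $2$. Each point on the right of \eqref{eq:laurent} then lies in
$\Delta(\delta)$, is at distance one from $q$, and has one zero coordinate fewer.
At most $n$ repetitions prove (a). For (b), choose $j\in J$ different from the at
most $4D$ indices at which one of the vectors $q+\delta$ vanishes.
\end{proof}

Let $X=\Hom_{\F_p}(V,\F_p)$, a compact space on which $Q$ acts by
$(q\xi)(v)=\xi(v^q)$. Regard elements of $V$ as functions on $X$. Let $A_k$ be
the $\F_p$-span of the pointwise products of at most $k$ elements of $V$,
including the constant function $1$. Define
\[
 A=A_D,\qquad f^q(\xi)=f(q\xi),\qquad H=A\rtimes Q.
\]
The group law of $A$ is addition; a product of functions always means the
pointwise product.

\begin{proposition}[The metabelian base]
\label{prop:base}
The $\Z Q$-module $A$ is finitely generated, and $H$ is finitely presented.
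\end{proposition}

\begin{proof}
Let $A(\delta)$ be the span of the products of at most $D$ monomials located in
$\Delta(\delta)$. It is finite, and $A(\delta)^q=A(\delta-q)$.
Lemma~\ref{lem:inner} gives
\begin{equation}
\label{eq:reduce}
 A(\delta)=\sum_{j\in J}A(\delta-e_j)\qquad(|\delta|\ge n,\ |J|>4D).
\end{equation}
Fix $\delta$ with $|\delta|=n$. By \eqref{eq:reduce}, $A$ is the sum of the
$Q$-translates of $A(\delta)$.

Write a nonzero character as $\chi(q)=\sum_i\chi_iq_i$. The $\chi_i$ are not all
equal, so their minimum and maximum are attained on disjoint subsets of a set of
size $8D+1$. After replacing $\chi$ by $-\chi$ if necessary, the minimum $\chi_i$
is attained at most $4D$ times. Then $J=\{j:\chi_j>\chi_i\}$ has more than $4D$
elements, and
\[
 A(\delta)\subset A(\delta+e_i)=\sum_{j\in J}A(\delta)^{e_j-e_i},\qquad
 \chi(e_j-e_i)>0\quad(j\in J).
\]
By iteration, each translate of $A(\delta)$ lies in
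$\sum_{\chi(q)\ge0}A(\delta)^q$. Lemma~\ref{lem:BS} applies.
\end{proof}

For $a\in V$ and $c\in\F_p$, the indicator function of $\{a=c\}\subset X$ is
\[
 \eps_{a,c}=1-(a-c)^{p-1}\in A_{p-1}.
\]
Division of polynomials in one variable shows that, for $c'\ne c$,
\begin{equation}
\label{eq:indicators}
 \eps_{a,c'}\in(a-c)A_{p-2},\qquad
 \eps_{a,c}-1\in(a-c)A_{p-2}.
\end{equation}

\section{Solvable covers from local relations}
\label{sec:covers}

A \emph{coefficient datum} is a nontrivial finitely presented solvable group $S$
together with an automorphism $\sigma$ such that
\begin{equation}
\label{eq:datum}
 \sigma^p=1,\qquad [S,\sigma]=S.
\end{equation}
The simplest example is $p=2$, $S=C_3$, with $\sigma$ the inversion. Fix a datum
and a finite generating set $\Sigma$ of $S$.

The group $H$ acts on the group $S^X$ of all functions $X\to S$ by
\[
 \varphi^f(\xi)=\varphi(\xi)^{\sigma^{f(\xi)}},\qquad
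 \varphi^q(\xi)=\varphi(q\xi).
\]
For $U\subset X$, let $S_U$ consist of the functions constant on $U$ and trivial
outside $U$. Identify $S$ with $S_X$. By \eqref{eq:datum},
\begin{equation}
\label{eq:cut}
 [S_U,\eps_{a,c}]=S_{U\cap\{a=c\}}.
\end{equation}

Let $W$ be the sum of the $V_q$ with $q$ within distance $n$ of $0$. Let $A_W$ be
the finite group spanned by products of at most $D$ elements of $W$. Let
$L\le S^X$ consist of the functions depending only on $\xi|_W$. This is a finite
direct power of $S$, so it is finitely presented. Repeated use of \eqref{eq:cut}
shows that $L$ is generated by the finite family $s^f$, where $s\in\Sigma$ and
$f\in A_W$. Choose a finite set $\mathcal R$ of defining relators for $L$ on this
family. Reading $s^f$ as a conjugate in $H*S$, define
\begin{equation}
\label{eq:cover}
 \Gamma=(H*S)\big/\nc{\,[S,Q],\ \mathcal R\,}.
\end{equation}

The group $\Gamma$ is finitely presented, and
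\[
 \Gamma=M\rtimes H,\qquad M=\gp{S^f:f\in A}.
\]
The relators $\mathcal R$ give an $A_W$-equivariant homomorphism $L\to\Gamma$
that is the identity on $S$. In particular, the constant function $1\in A$ acts
on $S$ as $\sigma$; we also denote this element of $\Gamma$ by $\sigma$. All the
relators hold in $S^X\rtimes H$. Hence each $\xi\in X$ gives a homomorphism
\begin{equation}
\label{eq:evaluation}
 \operatorname{ev}_\xi:M\rtimes A\longrightarrow S\rtimes\gp\sigma,\qquad
 s\longmapsto s,\quad f\longmapsto\sigma^{f(\xi)}.
\end{equation}

We shall prove that $\Gamma$ is solvable. For a monomial $a$ and $c\in\F_p$,
define subgroups of $M$ by
\[
 S_{a,c}=[S,\eps_{a,c}],\qquad M_{a,c}=\gp{S_{a,c}^{\,g}:g\in A_{p-1}}.
\]
Since $A$ is abelian, an element of $A$ that centralizes $S_{a,c}$ also
centralizes $M_{a,c}$.

\begin{lemma}[Local relations]
\label{lem:local}
Let $a$ be a monomial located at $q$, and let $a_i,b_j$ denote monomials located
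within distance $n$ of $q$.
\begin{enumerate}
\item[(a)] The groups $S_{a,c}$ commute for distinct $c$, and their product
contains $S$.
\item[(b)] For $0\le k<D$, the element $(a-c)b_1\cdots b_k$ centralizes
$S_{a,c}$.
\item[(c)] If $a=a_1+\cdots+a_m$, then
\[
 S_{a,c}\le\Bigl\langle\,\bigcap_{i=1}^mM_{a_i,c_i}:c_1+\cdots+c_m=c\Bigr\rangle.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
As $Q$ centralizes $S$, we may conjugate so that $q=0$. All the monomials then
lie in $W$, and we can compute in $L$. By \eqref{eq:cut}, $S_{a,c}$ is the image
of $S_{\{a=c\}}$. The sets $\{a=c\}$ partition $X$, which gives (a). The function
in (b) vanishes on $\{a=c\}$, which gives (b).

For (c), partition $\{a=c\}$ into the sets $U=\bigcap_i\{a_i=c_i\}$ with
$\sum_ic_i=c$. Then $S_{\{a=c\}}\le\prod_US_U$. For any fixed $i$, the group
$S_U$ is obtained from $S_{\{a_i=c_i\}}$ by taking commutators with the other
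$\eps_{a_j,c_j}$. Its image therefore lies in $M_{a_i,c_i}$.
\end{proof}

\begin{lemma}[Propagation]
\label{lem:propagation}
For every monomial $a$ and every $c\in\F_p$, the subgroup $(a-c)A_{D-1}$ of $A$
centralizes $M_{a,c}$.
\end{lemma}

\begin{proof}
It suffices to show that $f=(a-c)b_1\cdots b_k$ centralizes $S_{a,c}$ when $k<D$
and $a,b_1,\ldots,b_k$ are monomials located in some $\Delta(\delta)$. We use
induction on $|\delta|$. The case $|\delta|\le n$ is Lemma~\ref{lem:local}(b).

Let $|\delta|>n$. Write $a=\sum_ia_i$ as in Lemma~\ref{lem:inner}(a). Rewriting
each $b_j$ in the same way expresses $b_1\cdots b_k$ as a sum $\sum_lg_l$ of
products of $k$ monomials located at inner points. For each pair $(i,l)$, the
monomial $a_i$ and the factors of $g_l$ are located in a common
$\Delta(\delta-e_j)$, by Lemma~\ref{lem:inner}(b). By induction, $(a_i-c_i)g_l$
centralizes $M_{a_i,c_i}$ for every $c_i\in\F_p$. Whenever $\sum_ic_i=c$, it
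follows that
\[
 f=\sum_{i,l}(a_i-c_i)g_l
\]
centralizes $\bigcap_iM_{a_i,c_i}$. Now apply Lemma~\ref{lem:local}(c).
\end{proof}

\begin{lemma}[Commuting factors]
\label{lem:factors}
For every monomial $a$, the groups $M_{a,c}$ commute for distinct $c$, and
$M=\prod_cM_{a,c}$.
\end{lemma}

\begin{proof}
Let $c\ne c'$ and $g\in A_{p-1}$. The function $f=\eps_{a,c'}g$ lies in $A$
because $D=2(p-1)$. By \eqref{eq:indicators},
\[
 f\in(a-c)A_{D-1},\qquad f-g\in(a-c')A_{D-1}.
\]
Thus $f$ centralizes $S_{a,c}$ and acts on $S_{a,c'}$ as $g$ does. Conjugating
$[S_{a,c},S_{a,c'}]=1$ by $f$ gives $[S_{a,c},S_{a,c'}^{\,g}]=1$. Further
conjugation by $A_{p-1}$ gives $[M_{a,c},M_{a,c'}]=1$.

Put $M_0=\gp{S^g:g\in A_{p-1}}$. It contains every $M_{a,c}$, and
Lemma~\ref{lem:local}(a) gives $M_0=\prod_cM_{a,c}$ for every monomial $a$. We
show by induction that $A_k$ normalizes $M_0$ for $k\le D$. This is clear for
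$k=0$. If $a$ is a monomial and $g\in A_{k-1}$, then
Lemma~\ref{lem:propagation} and the induction hypothesis give
\[
 M_{a,c}^{\,ag}=M_{a,c}^{\,cg}\le M_0\qquad(c\in\F_p).
\]
So $ag$, which has finite order, normalizes $M_0$. These elements and the
constants span $A_k$. Hence $A$ normalizes $M_0$, and $M_0=M$.
\end{proof}

A \emph{pattern} is a finite list $\eta=((a_1,c_1),\ldots,(a_m,c_m))$ in which
the $a_i$ are distinct monomials and $c_i\in\F_p$. A point $\xi\in X$
\emph{matches} $\eta$ if $\xi(a_i)=c_i$ for all $i$. Define subgroups
recursively by
\[
 M_\varnothing=M,\qquad M_{\eta,(a,c)}=[M_\eta,\eps_{a,c}].
\]

\begin{lemma}[Refinement]
\label{lem:refine}
Let $\eta=((a_1,c_1),\ldots,(a_m,c_m))$ be a pattern.
\begin{enumerate}
\item[(a)] The group $M_\eta$ is $A$-invariant and $[M_\eta,\sigma]=M_\eta$. For
each further monomial $a$, we have $M_\eta=\prod_cM_{\eta,(a,c)}$.
\item[(b)] For fixed $a_1,\ldots,a_m$, the $p^m$ groups $M_\eta$ commute with one
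another and have product $M$. In particular, each is normal in $M$.
\item[(c)] If $F$ is a polynomial over $\F_p$ of degree at most $D$, then
$F(a_1,\ldots,a_m)$ acts on $M_\eta$ as $\sigma^{F(c_1,\ldots,c_m)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $S^f$ equals $[S^f,\sigma]$, so $[M,\sigma]=M$. Let $T\le M$ be any
$A$-invariant subgroup with $[T,\sigma]=T$. The groups $T_c=[T,\eps_{a,c}]$ are
$A$-invariant and normal in $T$. By \eqref{eq:indicators} and
Lemma~\ref{lem:propagation}, $\eps_{a,c}$ acts as $\sigma$ on $M_{a,c}$ and
trivially on $M_{a,c'}$ for $c'\ne c$. Lemma~\ref{lem:factors} therefore gives
$T_c\le M_{a,c}$.

Every $\eps_{a,c}$ acts trivially on $T/\prod_cT_c$, and hence so does their sum
$\sigma$. Thus $T=\prod_cT_c$. The factors commute, so
\[
 T_c=[T,\eps_{a,c}]=[T_c,\eps_{a,c}]=[T_c,\sigma].
\]
Induction proves (a) and shows that $M_\eta\le\bigcap_iM_{a_i,c_i}$. This
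inclusion and Lemma~\ref{lem:factors} give (b). Finally,
\[
 F(a_1,\ldots,a_m)-F(c_1,\ldots,c_m)\in\sum_i(a_i-c_i)A_{D-1},
\]
so (c) follows from Lemma~\ref{lem:propagation}.
\end{proof}

\begin{proposition}[Solvability]
\label{prop:solvable}
The group $\Gamma$ is solvable, with $\dl(\Gamma)\le\dl(S)+3$. If $S$ is cyclic,
then $M$ is abelian and $\dl(\Gamma)\le3$.
\end{proposition}

\begin{proof}
Put $d=\dl(S)$. Take $f_1,\ldots,f_k\in A$, and write them as polynomials of
degree at most $D$ in distinct monomials $a_1,\ldots,a_m$. Let $\eta$ range over
the patterns on these monomials. On the normal subgroup $M_\eta$ of $M$, each
$f_j$ acts as some power $\sigma^l$. Thus, for $s\in S$, conjugation by $s^{f_j}$
agrees on $M_\eta$ with conjugation by $s^{\sigma^l}\in S$. The image of
$T=\gp{S^{f_1},\ldots,S^{f_k}}$ in $\operatorname{Aut}(M_\eta)$ therefore lies
in the image of $S$. It follows that $T^{(d)}$ centralizes every $M_\eta$, and
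hence $M$. Since $M$ is the directed union of such groups $T$, the subgroup
$M^{(d)}$ is central in $M$. This gives $\dl(M)\le d+1$ and $\dl(\Gamma)\le d+3$.

Now let $S=\gp s$ and $s^\sigma=s^r$. Then $M'$ is central in $M$, and $\sigma$
acts on $M/M'$ as the $r$th power map. Write $s=\prod_\eta s_\eta$ with
$s_\eta\in M_\eta$. By Lemma~\ref{lem:refine}(c), all the $s^{f_j}$ lie in the
subgroup generated by $M'$ and the $s_\eta$. This subgroup is abelian. Hence the
generators of $M$ commute.
\end{proof}

\section{Quotients and forbidden patterns}
\label{sec:quotients}

For a finite set $\Pat$ of patterns, put
\[
 Y(\Pat)=\{\xi\in X:\text{no point of }Q\xi\text{ matches a member of }\Pat\}.
\]
Let $\Gamma(\Pat)$ be the quotient of $\Gamma$ by the finitely many relations
\begin{equation}
\label{eq:pattern-relators}
 [s,\eps_{a_1,c_1},\ldots,\eps_{a_m,c_m}]=1
 \qquad\bigl(s\in\Sigma,\ ((a_1,c_1),\ldots,(a_m,c_m))\in\Pat\bigr).
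\end{equation}
These relators lie in $M$. Thus the quotient of $\Gamma(\Pat)$ by the image of
$M$ is $H$.

\begin{proposition}[Support]
\label{prop:support}
\leavevmode
\begin{enumerate}
\item[(a)] If $Y(\Pat)$ contains a point not fixed by $Q$, then $S$ embeds in
$\Gamma(\Pat)$ and $\Gamma(\Pat)''\ne1$.
\item[(b)] If $Y(\Pat)=\varnothing$, then $\Gamma(\Pat)\cong H$.
\item[(c)] If $Y(\Pat)$ contains no finite $Q$-orbit, then every finite quotient
of $\Gamma(\Pat)$ is a quotient of $H$.
\end{enumerate}
\end{proposition}

\begin{proof}
The kernel of $\Gamma\to\Gamma(\Pat)$ is the normal closure in $M\rtimes A$ of
the $Q$-conjugates of the relators \eqref{eq:pattern-relators}. Let
$\xi\in Y(\Pat)$. In each such conjugate, one of the indicator functions vanishes
at $\xi$. So $\operatorname{ev}_\xi$ kills the kernel, and $S$ embeds in
$\Gamma(\Pat)$. If $q\xi\ne\xi$, there is $v_0\in V$ for which $v=v_0^q-v_0$
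satisfies $\xi(v)=1$. Then $v\in\Gamma'$, and
\[
 [[S,v],v]\le\Gamma'',\qquad
 \operatorname{ev}_\xi\bigl([[S,v],v]\bigr)=[[S,\sigma],\sigma]=S\ne1.
\]
This proves (a).

Let $\pi$ be a homomorphism defined on $\Gamma$ that factors through
$\Gamma(\Pat)$. We claim that
\begin{equation}
\label{eq:support}
 \pi(M)\ne1\quad\Longrightarrow\quad
 \exists\,\xi\in Y(\Pat):\ \xi(V\cap\ker\pi)=0.
\end{equation}
Since $M$ is solvable, $\overline M=\pi(M)/\pi(M)'$ is nonzero. Write it
additively, and let $\partial_{a,c}$ be its endomorphism induced by
$x\mapsto[x,\eps_{a,c}]$. These endomorphisms commute with one another and with
the action of $A$. The image of $M_\eta$ is
\[
 \overline M_\eta=\partial_{a_1,c_1}\cdots\partial_{a_m,c_m}\overline M.
\]
If $\eta$ is a $Q$-translate of a member of $\Pat$, this composite kills the
images of all $s\in\Sigma$, and hence all their $A$-conjugates. In that case
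$\overline M_\eta=0$.

List all monomials without repetition as $a_1,a_2,\ldots$. By
Lemma~\ref{lem:refine}(a), we can choose $c_1,c_2,\ldots$ successively so that
$\overline M_\eta\ne0$ for every initial pattern $\eta$ of the list $(a_i,c_i)$.
On each such $\overline M_\eta$, the element $\sigma$ acts with order exactly
$p$, because $[M_\eta,\sigma]=M_\eta$. Suppose a finite $\F_p$-linear combination
$\sum_i\beta_ia_i$ lies in $\ker\pi$; this includes the case where it is zero.
For long enough $\eta$, it acts on $\overline M_\eta$ both trivially and as
$\sigma^{\sum\beta_ic_i}$. Hence $\sum_i\beta_ic_i=0$. Thus $a_i\mapsto c_i$
defines a point $\xi\in X$ vanishing on $V\cap\ker\pi$. Every pattern $\eta$
matched by $\xi$ is contained in an initial pattern, so $\overline M_\eta\ne0$.
Therefore $\xi\in Y(\Pat)$, proving \eqref{eq:support}.

Taking $\pi$ to be the quotient map onto $\Gamma(\Pat)$ proves (b), and completes
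the proof of \eqref{eq:strategy}. If $\pi$ has finite image, then
$Q_0=Q\cap\ker\pi$ has finite index in $Q$, and $v^q-v\in\ker\pi$ for $v\in V$
and $q\in Q_0$. A point as in \eqref{eq:support} would be fixed by $Q_0$. Under
the hypothesis of (c), therefore, $\pi(M)=1$.
\end{proof}

\section{Frobenius interpolation and the domino problem}
\label{sec:domino}

The relations \eqref{eq:laurent} prevent us from prescribing a point of $X$
freely at all locations. We first show that it can carry any information that is
sufficiently sparse in the $p$-adic sense. We then give local rules that force
large squares and have a solution of this sparse kind.

In this section we identify $Q$ with $\Z^n$ by omitting $q_0$, and
$e_1,\ldots,e_n$ are the unit vectors of $\Z^n$. Put
\[
 \Dig=\{0,\ldots,p-1\}^n,\qquad
 \Lin=\{q\mapsto\zeta(t^q):\zeta\in\Hom_{\F_p}(R,\F_p)\}\subset\F_p^{\Z^n}.
\]
The space $\Lin$ is linear and compact. It contains the constants, since
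evaluation at $x_1=\cdots=x_4=0$ sends every $t^q$ to $1\in E$.

\begin{lemma}[Frobenius interpolation]
\label{lem:frobenius}
Suppose that $U\subset\Dig$ spans a subspace of dimension at most four in
$\F_p^n$. Given $\theta_u\in\Lin$ for $u\in U$, there is $\theta\in\Lin$ with
\[
 \theta(u+pq)=\theta_u(q)\qquad(u\in U,\ q\in\Z^n).
\]
\end{lemma}

\begin{proof}
We show that the $\F_p$-linear map
\begin{equation}
\label{eq:frobenius}
 R^U\longrightarrow R,\qquad (r_u)\longmapsto\sum_{u\in U}t^ur_u^{\,p}
\end{equation}
is injective. Choose $I\subset\{1,\ldots,n\}$ of size four such that the
restrictions $u|_I$, $u\in U$, are distinct. The $t_i$ with $i\in I$ are affine
coordinates for $E[x_1,\ldots,x_4]$. In these coordinates every other $t_j$ has
nonzero constant term, since any five of the forms are independent. Thus $R$
embeds in $E[[t_i:i\in I]][t_i^{-1}:i\in I]$. The lexicographically least
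exponent of a nonzero series is additive under multiplication. For a nonzero term
$t^ur_u^p$, it is congruent to $u|_I$ modulo $p$. These exponents are distinct,
so the terms cannot cancel.

Let $\zeta_u$ be a functional defining $\theta_u$. By injectivity, the functional
$(r_u)\mapsto\sum_u\zeta_u(r_u)$ extends through \eqref{eq:frobenius} to a
functional $\zeta$ on $R$. It satisfies $\zeta(t^{u+pq})=\zeta_u(t^q)$.
\end{proof}

For $J\subset\{1,\ldots,n\}$ with $|J|\le2$, let $\Dig_J$ be the set of digits
supported in $J$, and put
\[
 \nu_J(q)=\min_{j\notin J}\operatorname{ord}_p(q_j),\qquad \nu_i=\nu_{\{i\}}.
\]
Expand $q\in\Z_{>0}^n$ as $\sum_lp^lu_l$ with $u_l\in\Dig$. Then $k=\nu_J(q)$ is
the first index with $u_k\notin\Dig_J$. A function
$\varphi:\Z_{>0}^n\to\{0,1\}$ is \emph{$J$-thin} if $\varphi(q)$ depends only on
the string $u_0,\ldots,u_{k+1}$, where $k=\nu_J(q)$.

\begin{lemma}[Thin functions]
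\label{lem:thin}
There are an integer $N_J$ and a map $\Phi_J:\F_p^{N_J}\to\F_p$ such that every
$J$-thin function has the form
\[
 \varphi(q)=\Phi_J\bigl(\theta_1(q),\ldots,\theta_{N_J}(q)\bigr)
 \quad(q\in\Z_{>0}^n)
\]
for some $\theta_1,\ldots,\theta_{N_J}\in\Lin$.
\end{lemma}

\begin{proof}
For a string $\omega=(u_0,\ldots,u_{k-1})\in\Dig_J^k$, put
$[\omega]=\sum_lp^lu_l$. For $u\in\Dig\setminus\Dig_J$ and $v\in\Dig$, let
$\gamma(\omega,u,v)$ be the value of $\varphi$ at points whose expansion begins
with $\omega,u,v$.

Fix distinct $u,u'\in\Dig\setminus\Dig_J$ and distinct $v,v'\in\Dig$. By
Lemma~\ref{lem:frobenius}, some $\mu\in\Lin$ equals $1$ on $v+p\Z^n$ and $0$ on
$v'+p\Z^n$. We claim that, for any family of scalars $\gamma_\omega$, there is
$\theta\in\Lin$ with
\begin{equation}
\label{eq:thin}
 \theta\bigl([\omega]+p^k(u+pq)\bigr)=\gamma_\omega\,\mu(q),\qquad
 \theta\bigl([\omega]+p^k(u'+pq)\bigr)=0
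\end{equation}
for all $k\ge0$, $\omega\in\Dig_J^k$ and $q\in\Z^n$. By compactness it suffices
to arrange this for $k<K$, which we do by induction on $K$. The case $K=0$ is
empty. For the step, apply Lemma~\ref{lem:frobenius} to
$U=\Dig_J\cup\{u,u'\}$. Prescribe $\gamma_\varnothing\mu$ at $u$ and $0$ at $u'$.
At each $u_0\in\Dig_J$, prescribe the function given by the induction hypothesis
for the family $\omega\mapsto\gamma_{(u_0,\omega)}$.

Let $\theta_{u,v,u',v'}$ satisfy \eqref{eq:thin} with
$\gamma_\omega=\gamma(\omega,u,v)$. Then
\[
 \varphi(q)=\sum_{u,v}\ \prod_{u'\ne u,\ v'\ne v}\theta_{u,v,u',v'}(q).
\]
Indeed, let the expansion of $q$ begin with $\omega,u_k,u_{k+1}$, where
$k=\nu_J(q)$. If $u\ne u_k$, a factor with $u'=u_k$ vanishes. If $u=u_k$ and
$v\ne u_{k+1}$, a factor with $v'=u_{k+1}$ vanishes. In the remaining product,
every factor equals $\varphi(q)\in\{0,1\}$. The displayed polynomial does not
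depend on $\varphi$.
\end{proof}

We turn to the local rules. Call a vector $\tau$ with entries in $\Z$, $\Z/p$ or
$\Z/p^2$ \emph{$i$-free} if $\tau_j\not\equiv0\pmod p$ for some $j\ne i$. A
\emph{labelling} is a family of maps $\lambda_i:\Z^n\to(\Z/p^2)^n$,
$1\le i\le n$; we view $\lambda_i(q)$ as the label of the edge from $q$ to
$q+e_i$. It is \emph{valid at $q$} if there is a \emph{type}
$\tau\in(\Z/p^2)^n$, nonzero modulo $p$, such that for every $i$:
\begin{enumerate}
\item[(V1)] if $\tau$ is $i$-free, then $\lambda_i(q)=\tau$ and
$\lambda_i(q-e_i)=\tau-e_i$;
\item[(V2)] if $\tau$ is not $i$-free, then $\lambda_i(q)=\lambda_i(q-e_i)$; if
in addition $\lfloor\tau/p\rfloor\in(\Z/p)^n$ is $i$-free, then
$\lambda_i(q)\equiv\lfloor\tau/p\rfloor\pmod p$.
\end{enumerate}
Floors are taken coordinatewise. A labelling is \emph{aligned} if
$\lambda_i(q)\equiv q\pmod p$ whenever $q$ is $i$-free. The \emph{standard
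labels} are
\[
 \lambda_i^\circ(q)=\bigl\lfloor q/p^{\nu_i(q)}\bigr\rfloor\bmod p^2
 \qquad(\nu_i(q)<\infty).
\]

\begin{lemma}[Hierarchy]
\label{lem:hierarchy}
The standard labels are valid at every $q\in\Z_{>0}^n$. If $\lambda$ is aligned
and valid everywhere, then for each $K\ge0$ there is $u\in p\Z^n$ such that
\[
 \lambda_i(q+u)=\lambda_i^\circ(q)\qquad\text{whenever }\nu_i(q)<K.
\]
\end{lemma}

\begin{proof}
For the first assertion, put $k=\nu_\varnothing(q)$ and $\tau=q/p^k\bmod p^2$.
If $\tau$ is $i$-free, then $\nu_i(q)=k$ and (V1) holds. Otherwise
$\nu_i(q)>k=\operatorname{ord}_p(q_i)$, so subtracting $e_i$ does not change the
floor defining $\lambda_i^\circ(q)$. In this case $\lfloor\tau/p\rfloor$ is
$i$-free exactly when $\nu_i(q)=k+1$. This gives (V2).

For the second assertion we use induction on $K$, the case $K=0$ being empty. If
$q$ is $i$-free, alignment gives $\lambda_i(q)\ne\lambda_i(q-e_i)$, so (V1)
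applies. Thus every $q\notin p\Z^n$ has a unique type $\tau(q)$, congruent to $q$
modulo $p$, and
\[
 \tau(q+e_i)=\tau(q)+e_i\qquad\text{if $q$ is $i$-free}.
\]
These edges connect $\Z^n\setminus p\Z^n$: if $p\nmid q_j$, first move every
other coordinate to $1$, and then move $q_j$ to $1$. Hence $\tau(q)-q$ is
constant. After a translation by an element of $p\Z^n$, we may assume that
$\tau(q)\equiv q\pmod{p^2}$. Then $\lambda_i(q)=\lambda_i^\circ(q)$ for $i$-free
$q$.

Put $\lambda'_i(q)=\lambda_i(pq)$. Rule (V2) at the points $pq+me_i$, $0<m<p$,
shows that
\[
 \lambda_i(pq+me_i)=\lambda_i'(q)\qquad(0\le m<p)
\]
and that $\lambda'$ is aligned. The $2n$ labels around $q$ in $\lambda'$ are
those around $pq$ in $\lambda$, so $\lambda'$ is valid everywhere. When $q$ is
not $i$-free and $\nu_i(q)<\infty$, we have
\[
 \lambda_i(q)=\lambda_i'(\lfloor q/p\rfloor),\qquad
 \lambda_i^\circ(q)=\lambda_i^\circ(\lfloor q/p\rfloor),\qquad
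 \nu_i(q)=\nu_i(\lfloor q/p\rfloor)+1.
\]
If $u'\in p\Z^n$ works for $\lambda'$ and $K$, then $pu'\in p^2\Z^n$ therefore
works for $\lambda$ and $K+1$.
\end{proof}

Call a site $q$ \emph{marked} if coordinates $3,\ldots,n$ of both $\lambda_1(q)$
and $\lambda_2(q)$ are divisible by $p$. If $k=\nu_{\{1,2\}}(q)<\infty$, then
$\nu_1(q)=\min\{k,\operatorname{ord}_p(q_2)\}$, and similarly for $\nu_2(q)$. For
the standard labels it follows that
\begin{equation}
\label{eq:marked}
 q\text{ is marked}\quad\Longleftrightarrow\quad
 p^k\nmid q_1\ \text{ and }\ p^k\nmid q_2.
\end{equation}

\begin{proposition}[The domino problem in $X$]
\label{prop:domino}
There is $N$, depending only on $p$, for which the following holds. From a set
$\Forb$ of binary $h\times h$ arrays one can compute a finite set $\Pat$ of
patterns such that $Y(\Pat)$ contains no finite $Q$-orbit and
\[
 Y(\Pat)=\varnothing\quad\Longleftrightarrow\quad Z(\Forb)=\varnothing.
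\]
\end{proposition}

\begin{proof}
A \emph{configuration} is a triple $(\rho,\lambda,z)$ consisting of a map
$\rho:\Z^n\to(\Z/p)^n$, a labelling $\lambda$, and a map $z:\Z^n\to\{0,1\}$. Its
values at a site form a letter of a finite alphabet $\Omega$, independent of
$\Forb$. Consider the following rules at $q$.
\begin{enumerate}
\item[(1)] For every $i$, $\rho(q+e_i)=\rho(q)+e_i$, and
$\lambda_i(q)\equiv\rho(q)\pmod p$ if $\rho(q)$ is $i$-free.
\item[(2)] The labelling is valid at $q$.
\item[(3)] If all sites $q+le_1+me_2$ with $0\le l,m<h$ are marked, then the
values of $z$ on this square do not form a member of $\Forb$.
\end{enumerate}

Fix a binary code for each of the components
$\rho,\lambda_1,\ldots,\lambda_n,z$. Assign the set $J=\varnothing$ to each bit
of $\rho$, the set $J=\{i\}$ to each bit of $\lambda_i$, and $J=\{1,2\}$ to $z$.
Give each bit its own block of $N_J$ coordinates, and let $N$ be the total.
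Applying the maps $\Phi_J$ and decoding gives a map $\Phi:\F_p^N\to\Omega$; we
assign a fixed letter when the result is not a code. With $b_1,\ldots,b_N$ the
standard basis of $V=R^N$, associate to $\xi\in X$ the configuration
\[
 (\Psi\xi)(q)=\Phi\bigl(\xi(b_1^q),\ldots,\xi(b_N^q)\bigr).
\]
The map $\Psi$ commutes with translations. The rules at $0$ involve finitely
many of the monomials $b_j^q$. Let $\Pat$ consist of all assignments of values to
these monomials that violate a rule at $0$. This set is computable, and
$\xi\in Y(\Pat)$ exactly when $\Psi\xi$ obeys the rules everywhere.

Suppose $\xi\in Y(\Pat)$. By (1), a translate of its labelling is aligned. Fix
$k\ge1$. By Lemma~\ref{lem:hierarchy} with $K=k+1$, after a further translation
$\lambda_1$ and $\lambda_2$ are standard throughout the plane
$\Z^2\times\{(p^k,\ldots,p^k)\}$. By \eqref{eq:marked}, the marked sites of this
plane form squares of side $p^k-1$ separated by unmarked lines. Since $k$ is
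arbitrary, no positive multiple of $e_1$ fixes $\xi$, and the orbit of $\xi$ is
infinite. By (3), there are arbitrarily large binary squares avoiding $\Forb$.
Compactness gives $Z(\Forb)\ne\varnothing$.

Conversely, let $z_0\in Z(\Forb)$. For $q\in\Z_{>0}^n$ and $k=\nu_{\{1,2\}}(q)$,
put
\[
 \rho(q)=q\bmod p,\qquad \lambda_i(q)=\lambda_i^\circ(q),\qquad
 z(q)=z_0(q_1\bmod p^k,\ q_2\bmod p^k),
\]
using least nonnegative residues in the last formula. Rules (1) and (2) hold at
all sites with every coordinate at least $2$. So does (3): by \eqref{eq:marked},
a square of marked sites lies within one cell of side $p^k$, and thus carries an
array occurring in $z_0$. Every bit of this configuration is $J$-thin for the set
$J$ assigned to it. By Lemma~\ref{lem:thin}, the configuration is the restriction
of $\Psi\xi$ for some $\xi\in X$. Any limit point of the translates
$(m,\ldots,m)\xi$, as $m\to\infty$, lies in $Y(\Pat)$.
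\end{proof}

\section{Embeddings and laws}
\label{sec:proofs}

\begin{lemma}[Coefficient groups]
\label{lem:coefficients}
Every finitely presented solvable group $B$ embeds in the group $S$ of a
coefficient datum with $\dl(S)\le\dl(B)+1$. If $B=1$, then $S$ can be taken
cyclic.
\end{lemma}

\begin{proof}
Let $m\ge1$ be the exponent of the torsion subgroup of $B/B'$. Choose
$y_1,\ldots,y_k\in B$ mapping to a basis of $B/B'$ modulo torsion, and let
$\chi_1,\ldots,\chi_k:B\to\Z$ be the dual homomorphisms. Choose a prime
$\ell\ge\max\{3,m+k\}$ with $\ell\equiv1\pmod p$, and an element
$r\in\F_\ell^\times$ of order $p$. Put
\[
 T=\Bigl\{(g_i)\in B^{\F_\ell}:\prod_ig_i\in B'\Bigr\}.
\]
This group is finitely presented by Lemma~\ref{lem:pairs}, and $B$ embeds in it
by
\[
 g\longmapsto\bigl(\underbrace{g,\ldots,g}_{m},\,
 y_1^{-m\chi_1(g)},\ldots,y_k^{-m\chi_k(g)},1,\ldots,1\bigr).
\]
The affine group of $\F_\ell$ acts on $T$ by permuting coordinates. Let
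$S=T\rtimes\F_\ell$ be the extension by the translations, and let $\sigma$ be
induced by multiplication by $r$. It remains to prove $[S,\sigma]=S$.

For $i\ne j$, let $d_{ij}(g)\in T$ have $g$ in position $i$, $g^{-1}$ in
position $j$, and trivial entries elsewhere; put $d_{ii}(g)=1$. For distinct
$i,j,l$, the commutator $[d_{ij}(g),d_{il}(g')]$ has the single entry $[g,g']$ in
position $i$. It follows that the $d_{ij}(g)$ generate $T$. We have
$d_{ij}(g)d_{jl}(g)=d_{il}(g)$, and the class of $d_{ij}(g)$ in $S/S'$ depends
only on $g$ and $i-j$. Thus $i\mapsto d_{i0}(g)S'$ is a homomorphism
$\F_\ell\to S/S'$. Consequently $S/S'$ is an $\F_\ell$-vector space on which
$\sigma$ acts as the scalar $r\ne1$. The solvable group $S/[S,\sigma]$ therefore
has trivial abelianization, and is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $N$ by Proposition~\ref{prop:domino}, and let $H_p=H$. This group depends
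only on $p$, and is finitely presented by Proposition~\ref{prop:base}. Given
$B$, choose $(S,\sigma)$ by Lemma~\ref{lem:coefficients}, and fix a finite
presentation of the group $\Gamma$ in \eqref{eq:cover}.

Let $\Pat_k$ be the set of patterns computed from the set $\Forb_k$ of
Lemma~\ref{lem:berger}. Form $P_k$ by adding the relators
\eqref{eq:pattern-relators} for $\Pat_k$. Each indicator function occurring there
is an explicit $Q$-conjugate of one of the finitely many elements
$\eps_{b_j,c}$. Fixing words for those elements makes the sequence $P_k$
recursive.

Proposition~\ref{prop:solvable} gives (i). The set $Y(\Pat_k)$ has no finite
orbit, and is empty exactly when $k\in\Halt$. Parts (b), (a) and (c) of
Proposition~\ref{prop:support} give (ii), (iii) and (iv), respectively.
\end{proof}

The positive half of Theorem~\ref{thm:laws} needs a finite test for a law in a
virtually nilpotent group. We use Higman's deletion argument \cite{Higman}.

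\begin{lemma}[A finite test]
\label{lem:test}
Let $T=\gp\Sigma$ be a normal subgroup of $G$ that is nilpotent of class at most
$c$, and fix a transversal for $T$. Suppose that
$w(g_1h_1,\ldots,g_rh_r)=1$ whenever the $h_i$ lie in the transversal and the
$g_i$ are words in $\Sigma^{\pm1}$ of total length at most $c$. Then $G$
satisfies $w$.
\end{lemma}

\begin{proof}
Fix the $h_i$. Since $w(h_1,\ldots,h_r)=1$, the map
$\varphi(g)=w(g_1h_1,\ldots,g_rh_r)$ on $T^r$ is a pointwise product
$\prod_j\beta_j(g)^{\pm1}$, where the $\beta_j:T^r\to T$ are homomorphisms. Let
$z_1,\ldots,z_m$ be elements of $T^r$, each with one entry in $\Sigma^{\pm1}$ and
the others trivial. We prove $\varphi(z_1\cdots z_m)=1$ by induction on $m$, and
may assume $m>c$.

In the free group on symbols $z_{jl}$, put
$u_0=\prod_j(z_{j1}\cdots z_{jm})^{\pm1}$, with the same signs. Let $\kappa_l$ be
the endomorphism deleting all symbols with second index $l$, and put
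$u_l=u_{l-1}\kappa_l(u_{l-1})^{-1}$. The $\kappa_l$ are commuting idempotents, so
each of them kills $u_m$. Every nonconstant term in the Magnus expansion of $u_m$
thus has degree at least $m$, and $u_m$ lies in the $m$th term of the lower
central series. Now substitute $\beta_j(z_l)$ for $z_{jl}$. The image of $u_m$ is
trivial. It is also the product of $\varphi(z_1\cdots z_m)$ with values of
$\varphi^{\pm1}$ on shorter words, and these are trivial by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:laws}]
Suppose that $w$ is a law of $C_p\wr\Z$. The homomorphisms
$C_p\wr\Z^n\to C_p\wr\Z$ induced by homomorphisms $\Z^n\to\Z$ separate points, so
$C_p\wr\Z^n$ satisfies $w$. Since $A$ is a quotient of some $(\F_pQ)^m$, the
group $H_p$ is a quotient of a subgroup of $(C_p\wr\Z^n)^m$, and also satisfies
$w$. Free groups are residually finite $2$-groups, so some finite $2$-group $B$
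does not satisfy $w$. For this $B$, Theorem~\ref{thm:main} gives
\[
 G_k\text{ satisfies }w\quad\Longleftrightarrow\quad k\in\Halt,
\]
while every finite quotient of every $G_k$ satisfies $w$. Hence (a) and (c) both
fail.

Now assume (b). Let $G$ be a finitely presented solvable group whose finite
quotients satisfy $w$. If $G/G^{(i)}$ is virtually nilpotent, then
$G/G^{(i+1)}$ is residually finite by Lemma~\ref{lem:groves}. It therefore
satisfies $w$, and is virtually nilpotent by the same lemma. Induction on $i$
proves (c).

To prove (a), take a finite presentation of a solvable group $G$ and run two
searches in parallel. The first looks for a finite quotient violating $w$. By
(c), it succeeds exactly when $G$ violates $w$. The second runs through
homomorphisms from $G$ to finite groups, computing a transversal and Schreier
generators $\Sigma$ for each kernel, and through integers $c\ge1$. It looks for
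derivations, from the defining relators, of two finite families of equations:
the triviality of all left-normed commutators of length $c+1$ in $\Sigma$, and
the equations in Lemma~\ref{lem:test}. If it succeeds, $G$ satisfies $w$ by that
lemma. If $G$ satisfies $w$, then $G$ is virtually nilpotent by
Lemma~\ref{lem:groves}, and the search succeeds. Exactly one search terminates,
and it gives the answer.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Adian}
S.~I. Adian, \emph{Algorithmic unsolvability of problems of recognition of
certain properties of groups}, Dokl. Akad. Nauk SSSR \textbf{103} (1955),
533--535.

\bibitem{Baumslag}
G.~Baumslag, \emph{A finitely presented metabelian group with a free abelian
derived group of infinite rank}, Proc. Amer. Math. Soc. \textbf{35} (1972),
61--62.

\bibitem{BCM}
G.~Baumslag, F.~B. Cannonito and C.~F. Miller III, \emph{Some recognizable
properties of solvable groups}, Math. Z. \textbf{178} (1981), 289--295.

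\bibitem{BGS}
G.~Baumslag, D.~Gildenhuys and R.~Strebel, \emph{Algorithmically insoluble
problems about finitely presented solvable groups, Lie and associative algebras},
I, J. Pure Appl. Algebra \textbf{39} (1986), 53--94; II, J. Algebra \textbf{97}
(1985), 278--285.

\bibitem{BMS}
G.~Baumslag, A.~G. Myasnikov and V.~Shpilrain, \emph{Open problems in
combinatorial group theory}, online version,
\url{https://shpilrain.ccny.cuny.edu/gworld/problems/probmet.html}.

\bibitem{Berger}
R.~Berger, \emph{The undecidability of the domino problem}, Mem. Amer. Math.
Soc. \textbf{66} (1966).

\bibitem{BS}
R.~Bieri and R.~Strebel, \emph{Valuations and finitely presented metabelian
groups}, Proc. London Math. Soc. (3) \textbf{41} (1980), 439--464.

\bibitem{BHMS}
M.~R. Bridson, J.~Howie, C.~F. Miller III and H.~Short, \emph{On the finite
presentation of subdirect products and the nature of residually free groups},
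Amer. J. Math. \textbf{135} (2013), 891--933.

\bibitem{DRS}
B.~Durand, A.~Romashchenko and A.~Shen, \emph{Fixed-point tile sets and their
applications}, J. Comput. System Sci. \textbf{78} (2012), 731--764.

\bibitem{Grabowski}
\L.~Grabowski, \emph{Vanishing of $l^2$-cohomology as a computational problem},
arXiv:1202.1162.

\bibitem{Groves}
J.~R.~J. Groves, \emph{Varieties of soluble groups and a dichotomy of P.~Hall},
Bull. Austral. Math. Soc. \textbf{5} (1971), 391--410.

\bibitem{Hall}
P.~Hall, \emph{On the finiteness of certain soluble groups}, Proc. London Math.
Soc. (3) \textbf{9} (1959), 595--622.

\bibitem{Higman}
G.~Higman, \emph{Some remarks on varieties of groups}, Quart. J. Math. Oxford
(2) \textbf{10} (1959), 165--178.

\bibitem{Jayadevan}
A.~Jayadevan, \emph{Finite presentations of metabelian groups: effective
enumeration via Laurent relations}, arXiv:2609.10281.

\bibitem{Kharlampovich}
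O.~G. Kharlampovich, \emph{A finitely presented solvable group with unsolvable
word problem}, Math. USSR-Izv. \textbf{19} (1982), 151--169.

\bibitem{Ledrappier}
F.~Ledrappier, \emph{Un champ markovien peut \^etre d'entropie nulle et
m\'elangeant}, C. R. Acad. Sci. Paris S\'er. A--B \textbf{287} (1978),
A561--A563.

\bibitem{LS}
M.~Lohrey and B.~Steinberg, \emph{Tilings and submonoids of metabelian groups},
arXiv:0903.0648.

\bibitem{Rabin}
M.~O. Rabin, \emph{Recursive unsolvability of group theoretic problems}, Ann. of
Math. (2) \textbf{67} (1958), 172--194.

\bibitem{Robinson}
R.~M. Robinson, \emph{Undecidability and nonperiodicity for tilings of the
plane}, Invent. Math. \textbf{12} (1971), 177--209.

\bibitem{RY}
E.~Rowland and R.~Yassawi, \emph{A characterization of $p$-automatic sequences
as columns of linear cellular automata}, Adv. in Appl. Math. \textbf{63} (2015),
68--89.

\end{thebibliography}
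\end{document}
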